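\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\vep}{\varepsilon}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\quand}{\quad\text{and}\quad}

\begin{document}

\title{Lyapunov exponents of smooth cocycles over hyperbolic systems}
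\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lyapunov exponents of $C^\infty$ $\GL(2)$-cocycles over transitive Anosov diffeomorphisms and expanding maps are continuous functions of the cocycle, the base map and the equilibrium state. No bunching or irreducibility is assumed. The same holds in class $C^r$, under a sharp condition on $r$.
\end{abstract}

\maketitle

\section{Introduction}\label{s.introduction}

Lyapunov exponents are defined by limits along orbits (Furstenberg, Kesten~\cite{FKe}, Oseledets~\cite{Ose}), and nothing in their definition suggests that they should withstand perturbations. Often they do not. By the theorem of Ma\~n\'e and Bochi~\cite{Boc}, a continuous $\SL(2,\RR)$-cocycle over an aperiodic ergodic invertible system is a continuity point only if it is uniformly hyperbolic or its exponents vanish. Smoothness by itself is no remedy. Over irrational rotations the exponents are continuous in the analytic category (Bourgain, Jitomirskaya~\cite{BJ}) but not in the $C^\infty$ category (Wang, You~\cite{WY}).

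Over hyperbolic systems, a theory of continuity has been built in stages. Bocker, Viana~\cite{BoV} treated independent products of $2\times2$ matrices, and Avila, Eskin, Viana~\cite{AEV} extended their theorem to all dimensions. Malheiro, Viana~\cite{MV} treated Markov products of $2\times 2$ matrices, as a step towards Viana's conjecture that continuity holds for all fiber-bunched H\"older $\GL(2)$-cocycles. That conjecture was then proved by Backes, Brown, Butler~\cite{BBB}. In all these situations there are invariant holonomies, which identify the fibers along stable and unstable sets.

Fiber-bunching is a smallness condition, and much less is known without it. There are examples of discontinuity in the H\"older topology, due to Bocker, Viana~\cite{BoV}, Butler~\cite{But} and Mamani, Saraiva~\cite{MS}. On the positive side, Viana, Yang~\cite{VY} found certain continuity points over expanding maps, and Freijo, Marin~\cite{FM} proved continuity when one of the two holonomies exists and the exponents are close to each other. The role of fiber-bunching is singled out in \cite[Section~1]{AEV} as one of the main open questions in the subject; see also the survey~\cite{BP}.

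Here we answer that question for smooth two-dimensional cocycles: \emph{the Lyapunov exponents of $C^\infty$ $\GL(2)$-cocycles over hyperbolic systems are continuous everywhere.} This is Theorem~\ref{t.A} below. It follows from a statement in finite regularity (Theorem~\ref{t.B}), in which the H\"older exponent in the bunching condition is replaced with the full degree of smoothness. That condition is sharp (Theorem~\ref{t.C}), and the examples that show it also disprove Viana's conjecture \cite[Conjecture~6.3]{Dis} that a single holonomy suffices for continuity. The method applies to derivative cocycles as well (Theorem~\ref{t.D}). For instance, each of the three Lyapunov exponents of a volume-preserving Anosov diffeomorphism of $\TT^3$ is a continuous function of the diffeomorphism in the $C^\infty$ topology.

As in \cite{BoV,MV,BBB,AEV}, we start from an idea of Furstenberg, Kifer~\cite{FKi}: at a discontinuity point, the stationary measures of nearby cocycles must concentrate some mass on a repelling line. From there on, we have to manage without holonomies. We let the cocycle act on smooth sections over stable and unstable manifolds. This action satisfies a Lasota--Yorke inequality, of the kind familiar from transfer operators (Ruelle~\cite{Ru89}). We deduce that the iterates of a section remain in a compact set with high probability, uniformly in the cocycle. This may be viewed as a uniform version of the smoothness of Oseledets flags along invariant manifolds in Pesin theory (compare~\cite{Ru79}).

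The energy method of \cite[Chapter~10]{LLE} and \cite{MV,BBB} couples two random lines with different pasts, and it needs holonomies to compare them. We replace it with a maximum principle. We measure the distance from a single random line to a smooth \emph{test} line field over a stable manifold, and we optimize over all tests and all stable manifolds. The quantity to be optimized is a truncated logarithm of the distance, akin to the additive Margulis functions of \cite{AEV}. It turns out that a nearly optimal test must be close to the repelling line, and then pulling it back produces a better test.

Section~\ref{s.statement} contains the statements. In Section~\ref{s.leafwise} we formulate a symbolic result, Theorem~\ref{t.key}, from which the continuity theorems are deduced in Section~\ref{s.proofmain}. Sections~\ref{s.sections} through~\ref{s.maximum} prove Theorem~\ref{t.key}. The examples of discontinuity are constructed in Section~\ref{s.examples}.

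\section{Statement of main results}\label{s.statement}

Let $M$ be a compact connected Riemannian manifold. We call $f:M\to M$ \emph{hyperbolic} if it is either a transitive $C^\infty$ Anosov diffeomorphism or a $C^\infty$ expanding map. Every H\"older function $\psi:M\to\RR$ has a unique equilibrium state $\mu_{f,\psi}$. We write $(f_k,\psi_k)\to(f,\psi)$ if $f_k\to f$ in the $C^\infty$ topology and $\psi_k\to\psi$ uniformly, with the $\psi_k$ bounded in some H\"older norm. This covers the measures of maximal entropy and the SRB measures of the maps $f_k$, including invariant volumes.

Given a continuous map $A:M\to\GL(2,\CC)$, let $A^n(x)=A(f^{n-1}x)\cdots A(x)$. The \emph{Lyapunov exponents} are the $\mu_{f,\psi}$-almost sure limits
$$
\lambda_+(f,\psi,A)=\lim_n\frac1n\log\|A^n(x)\|,\qquad
\lambda_-(f,\psi,A)=\lim_n\frac1n\log\|A^n(x)^{-1}\|^{-1}.
$$

\begin{maintheorem}\label{t.A}
Let $f$ be hyperbolic. If $(f_k,\psi_k)\to(f,\psi)$ and $A_k\to A$ in $C^\infty(M,\GL(2,\CC))$, then $\lambda_\pm(f_k,\psi_k,A_k)\to\lambda_\pm(f,\psi,A)$.
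\end{maintheorem}

For example, the Lyapunov exponent of a Schr\"odinger cocycle over $f$ is jointly continuous in the energy and the $C^\infty$ potential, however large the potential may be.

Given $r>0$, write $r=\bar r+\alpha$ with $\bar r$ an integer and $0<\alpha\le1$. A map is of class $C^r$ if its derivative of order $\bar r$ exists and is $\alpha$-H\"older. (For integer $r$ this class is slightly larger than the usual one.) Let $TM=E^u\oplus E^s$ be the hyperbolic splitting, with $E^s=0$ in the expanding case, and let
$$
\theta_N(f)=\sup_{x\in M}\max\big\{\|Df^N|E^s_x\|,\ \|(Df^N|E^u_x)^{-1}\|\big\}.
$$
We say that $A$ is \emph{$r$-bunched} if there is $N\ge1$ such that
\begin{equation}\label{eq.bunched}
\theta_N(f)^r\,\sup_{x\in M}\|A^N(x)\|\,\|A^N(x)^{-1}\|<1 .
\end{equation}

\begin{maintheorem}\label{t.B}
Let $f$ be hyperbolic and $A$ be $r$-bunched. If $(f_k,\psi_k)\to(f,\psi)$ and $A_k\to A$ uniformly, with the $A_k$ bounded in $C^r$, then $\lambda_\pm(f_k,\psi_k,A_k)\to\lambda_\pm(f,\psi,A)$.
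\end{maintheorem}

Every cocycle is $r$-bunched for large $r$, so Theorem~\ref{t.B} implies Theorem~\ref{t.A}. For $r\le1$, condition \eqref{eq.bunched} is a form of fiber-bunching, and we get a new proof of the corresponding case of~\cite{BBB}. The constant $1$ in \eqref{eq.bunched} cannot be increased, for any $r$:

\begin{maintheorem}\label{t.C}
Let $f$ be the doubling map of $\TT^1$ or the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\TT^2$, endowed with Lebesgue measure, and let $\theta=\theta_1(f)$. Given $r>0$ and $\tau>\theta^{-r}$, there are $C^\infty$ maps $A,B_n:M\to\SL(2,\RR)$ such that $\sup\|A\|\,\|A^{-1}\|=\tau$ and $B_n\to A$ in $C^r$, but $\limsup_n\lambda_+(B_n)<\lambda_+(A)$.
\end{maintheorem}

A cocycle over the doubling map lifts to a cocycle over the two-sided shift which is constant on local stable sets, and so has the identity as a stable holonomy. Thus uniform convergence of the cocycles and of one family of holonomies does not imply convergence of the exponents, contrary to \cite[Conjecture~6.3]{Dis} (see also \cite[Conjecture~1]{FM}).

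\begin{maintheorem}\label{t.D}
Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism and $F$ be a $C^\infty$ automorphism of a vector bundle over $M$ that covers $f$. Assume that $F$ has a dominated splitting into subbundles of rank at most $2$. If $(f_k,\psi_k)\to(f,\psi)$ and $F_k\to F$ in the $C^\infty$ topology, with $F_k$ covering $f_k$, then all Lyapunov exponents of $(F_k,\mu_{f_k,\psi_k})$ converge to those of $(F,\mu_{f,\psi})$.
\end{maintheorem}

This applies to $F=Df$ whenever $E^u$ and $E^s$ have dimension at most $2$, and so to every Anosov diffeomorphism in dimension $3$. For derivative cocycles this was known under fiber-bunching \cite[Corollary~3.4]{BBB}. The question beyond that case comes up in Carrasco, Saghin \cite[Appendix~C]{CS}. The situation in the $C^1$ topology is very different, by Bochi, Viana~\cite{BcV}. We make no claim about bundles of rank $3$ or more without domination.

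\section{Leafwise smooth cocycles}\label{s.leafwise}

Let $\Sigma\subset\{1,\dots,q\}^\ZZ$ be a mixing subshift of finite type, with the distance $d(x,y)=2^{-\min\{|n|:\,x_n\ne y_n\}}$. Throughout, $\sigma$ denotes a fixed positive \emph{power} of the shift map. Write $x=(x^-,x^+)$ with $x^-=(x_n)_{n\le0}$ and $x^+=(x_n)_{n\ge0}$. The \emph{unstable leaf} and the \emph{stable leaf} of $x$ are
$$
W^u(x)=\{y:y^-=x^-\}\quand W^s(x)=\{y:y^+=x^+\}.
$$
Leaves are parametrized by $x^-$ and $x^+$, respectively. Two unstable leaves with the same symbol $x_0$ are identified with each other through the coordinate $x^+$, and similarly for stable leaves. This gives a meaning to uniform convergence of functions defined on a convergent sequence of leaves.

If $W$ is an unstable leaf then $\sigma^nW$ is a finite union of unstable leaves $W'$. We call them the \emph{descendants of generation $n$} of $W$, or its \emph{children} if $n=1$. The sets $\sigma^{-n}W'\subset W$ are the \emph{cylinders of generation $n$}; their diameter is at most $2^{-n}$. For stable leaves we use the same words, with $\sigma^{-1}$ in the place of $\sigma$.

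The index $k$ ranges over $\NN\cup\{\infty\}$, and it is omitted when $k=\infty$. A family $(g_k)_k$ of maps on $\Sigma$ is \emph{regular} if it is bounded in some H\"older norm and $g_k\to g_\infty$ uniformly. Let $\mu_k$ be the Gibbs states of a regular family of potentials. They are mixing and fully supported, and they have the following standard properties (see \cite{Bow} and \cite[Section~2.3 and Lemma~3.2]{BBB}).

\begin{enumerate}
\item[(M1)] $\mu_k=\rho_k\cdot(\mu_k^-\times\mu_k^+)|\Sigma$, where $\mu_k^\pm$ are the marginals and $\rho_k$ is continuous and positive. Moreover, $\mu_k\to\mu$ weakly and $\rho_k\to\rho$ uniformly. So, \emph{every} unstable leaf $W$ and stable leaf $V$ carry conditional probabilities $\mu_{k,W}=\rho_k(x^-,\cdot)\mu_k^+$ and $\mu_{k,V}=\rho_k(\cdot,x^+)\mu_k^-$, which vary continuously with $k$ and the leaf.
\item[(M2)] For every unstable leaf $W$,
$$
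\sigma^n_*\mu_{k,W}=\sum_{W'}p_k(W,W')\,\mu_{k,W'},\qquad p_k(W,W')=\mu_{k,W}(\sigma^{-n}W')\ge p_0^n,
$$
where the sum is over the descendants of generation $n$ and $p_0>0$ is a constant. The same holds for stable leaves, with $\sigma^{-1}$ in the place of $\sigma$.
\end{enumerate}

Let $G=\{g\in\GL(2,\CC):|\det g|=1\}$, and note that $\|g^{-1}\|=\|g\|$ for $g\in G$. Let $A_k:\Sigma\to G$ be a regular family, viewed as cocycles over $\sigma$. An \emph{unstable $C^r$ structure} for $(A_k)_k$ consists of a closed Euclidean ball $\BB$ (possibly of dimension zero), regular families $\iota_k:\Sigma\to\BB$ and $Q_k:\Sigma\to G$ and, for each $k$ and each unstable leaf $W'$, maps $h:\BB\to\BB$ and $a:\BB\to G$, such that:
\begin{enumerate}
\item[(S1)] if $\sigma x\in W'$ then
$$
\iota_k(x)=h(\iota_k(\sigma x))\quand A_k(x)Q_k(x)=Q_k(\sigma x)\,a(\iota_k(\sigma x));
$$
\item[(S2)] the maps $h$ and $a$ are uniformly bounded in $C^r$, with $\Lip h\le\theta$ and $\sup\|a\|\le\Lambda$ for constants $\theta>0$ and $\Lambda\ge1$ satisfying $\Lambda^2\theta^r<1$;
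\item[(S3)] there are $c_n>0$ such that, for all $k$, the image under $\iota_k$ of any cylinder of generation $n$ in any unstable leaf contains a ball of radius $c_n$.
\end{enumerate}
One should think of $\iota_k$ as a coordinate on local unstable manifolds and of $Q_k$ as a frame in which the cocycle is smooth along them. A \emph{stable $C^r$ structure} is the same thing for the inverse cocycles over $\sigma^{-1}$, with stable leaves in the place of unstable ones. Both notions are preserved when $(\sigma,A_k)$ is replaced with $(\sigma^n,A_k^n)$, and $(\theta,\Lambda)$ with $(\theta^n,\Lambda^n)$.

\begin{theorem}\label{t.key}
If $(A_k)_k$ has an unstable $C^r$ structure and a stable $C^r$ structure, then $\lambda_+(A_k,\mu_k)\to\lambda_+(A,\mu)$.
\end{theorem}

\section{Proof of Theorems~\ref{t.A}, \ref{t.B} and~\ref{t.D}}\label{s.proofmain}

Here we assume Theorem~\ref{t.key}. We use standard facts about hyperbolic maps, for which see \cite{Bow,KH,PU,Shu}. Finitely many values of $k$ may always be discarded.

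Suppose first that $f$ is Anosov. Cover $M$ with the interiors of the central parts of finitely many small smooth charts $\BB\times\BB^s$, so that the unstable manifold of $f_k$ through any point of a central part contains the graph of a map $\BB\to\BB^s$. We call these graphs \emph{plaques}. They are bounded in $C^r$, uniformly in $k$, for every $r$. We require the same for stable manifolds. Take a Markov partition for $f$ so fine that each rectangle $R_i$ lies in the interior of the central part of one of the charts, and fix such a chart for each $i$.

Let $\pi:\Sigma\to M$ be the coding map. Let $g_k\to\operatorname{id}$ be the conjugacies from $f$ to $f_k$ given by structural stability; they and their inverses are uniformly H\"older. Then $\pi_k=g_k\circ\pi$ is a regular family of codings, and $\mu_{f_k,\psi_k}$ is the image under $\pi_k$ of the Gibbs state $\mu_k$ of $\psi_k\circ\pi_k$.

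Let $\iota_k(x)$ be the $\BB$-coordinate of $\pi_k(x)$ in the chart associated with $x_0$. For each unstable leaf $W$ we have $\pi_k=\Gamma_W\circ\iota_k$ on $W$, where $\Gamma_W:\BB\to M$ parametrizes a plaque of $f_k$. Let $\sigma$ be the $N$th power of the shift. If $N$ is large and $W'$ is a child of $W$ then $f_k^{-N}$ sends the plaque of $W'$ into that of $W$. Define
$$
h=\Gamma_W^{-1}\circ f_k^{-N}\circ\Gamma_{W'} .
$$
These maps satisfy the first part of (S1), they are uniformly bounded in $C^r$, and $\Lip h\le C\theta_N(f_k)$ with $C$ independent of $N$ and $k$.

Each set $\pi(W)$ is an unstable fiber of a rectangle. Since rectangles have non-empty interior and product structure, $\pi(W)$ contains a ball of uniform radius in the unstable manifold. So the image of any cylinder of generation $n$ contains a ball whose radius depends only on $n$. The $g_k$ preserve unstable manifolds and their inverses are equicontinuous, so the same is true for $\pi_k$. This gives (S3). Stable leaves are handled in the same way.

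If $f$ is expanding, the plaques are the domains of the charts and $f_k^{-N}$ stands for the appropriate inverse branch. In this case $\pi_k$ is constant on stable leaves, and for them we take the ball to be a point.

\begin{proof}[Proof of Theorems~\ref{t.A} and~\ref{t.B}]
The sum of the two exponents equals $\int\log|\det A_k|\,d\mu_{f_k,\psi_k}$, which converges to the right limit. So we may divide $A_k$ by $|\det A_k|^{1/2}$ and assume that it takes values in $G$. Consider the cocycles $A_k^N\circ\pi_k$ over $\sigma$, and take $Q_k=\operatorname{id}$ and $a=A_k^N\circ\Gamma_W\circ h$. Then (S1) holds. If $N$ is a large multiple of the integer in \eqref{eq.bunched} then (S2) holds for all large $k$. The stable structure is obtained in the same way, and Theorem~\ref{t.key} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.D}]
Let $E_1\oplus\dots\oplus E_l$ be the dominated splitting of $F_k$, with the fastest bundle first. These bundles are uniformly H\"older and converge uniformly as $k\to\infty$. So the sum of the exponents in each of them converges, and we only have to consider one bundle $E_i$ of rank $2$.

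The bundles $H=E_1\oplus\dots\oplus E_i$ and $H'=E_1\oplus\dots\oplus E_{i-1}$ are $C^r$ along unstable plaques, for every $r$, with bounds independent of $k$. This is the $C^r$ section theorem \cite{HPS}: the graph transform contracts the fibers, by domination, and $f_k^{-1}$ contracts unstable manifolds.

Over each (small) chart, fix two smooth sections whose orthogonal projections to $H\cap(H')^\perp$ form a basis for all large $k$. Projecting this basis to $E_i$ along $H'$, we get a frame of $E_i$. The matrix of $F_k^N|E_i$ in these frames is that of the induced map on $H/H'$, and so it is uniformly $C^r$ along unstable plaques. Using the slow bundles instead, we get a second family of frames, in which the matrix is uniformly $C^r$ along stable plaques.

Use the first frames to write $F_k^N|E_i$ as a regular family of matrix cocycles over $\sigma$. Take $Q_k=\operatorname{id}$ for the unstable structure, and the change of frames as $Q_k$ for the stable one. Divide all matrices by $|\det|^{1/2}$. Fix $N$ such that $\Lip h\le1/2$. The bound $\Lambda$ does not depend on $r$, so (S2) holds when $r$ is large. Now apply Theorem~\ref{t.key}.
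\end{proof}

\section{Smooth sections}\label{s.sections}

We begin the proof of Theorem~\ref{t.key}. This section is written for the unstable structure, and it applies equally to the stable one. Constants never depend on $k$ or on the leaf.

A \emph{section} over an unstable leaf $W$ is a map $\phi\in C^r(\BB,\CC^2)$. It represents the vector field $v_\phi(x)=Q_k(x)\phi(\iota_k(x))$ on $W$. We write $\|\phi\|$ for the $C^r$ norm and $|\phi|_W$ for the maximum of $|\phi|$ on $\iota_k(W)$. For each child $W'$ of $W$, let
$$
\cL\phi=a\cdot(\phi\circ h).
$$
This is a section over $W'$, and $v_{\cL\phi}(\sigma x)=A_k(x)v_\phi(x)$ by (S1). Iterating, we get the \emph{descendants} of $\phi$, one over each descendant of $W$. For a $C^r$ map $\Phi$ from $\BB$ to the space of $2\times2$ matrices, we define similarly $\hat\cL\Phi=a\,(\Phi\circ h)\,a^{-1}$.

\begin{lemma}\label{l.LY}
After replacing $\sigma$ with any sufficiently large power, there is $C_0\ge1$ such that
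$$
\Lambda\,\|\cL\phi\|\le\tfrac12\|\phi\|+C_0|\phi|_W
\quand
\|\hat\cL\Phi\|\le\tfrac12\|\Phi\|+C_0|\Phi|_W .
$$
\end{lemma}

\begin{proof}
Fix $n$ and $x\in W$. For $0\le j\le n$, let $\phi_j$ be the descendant of $\phi$ over $W^u(\sigma^jx)$ and let $z_j=\iota_k(\sigma^jx)$. Let $\BB_j$ be the set of points of $\BB$ within distance $\theta^{n-j}\operatorname{diam}\BB$ from $z_j$. These sets are convex, $\BB_n=\BB$, and the corresponding map $h$ sends $\BB_{j+1}$ into $\BB_j$. Let $\tau_j$ be the $\alpha$-H\"older constant of $D^{\bar r}\phi_j$ on $\BB_j$ and $\omega_j=\max_{i\le\bar r}|D^i\phi_j(z_j)|$. Then $\omega_{j+1}\le C\omega_j$ and
$$
\|\phi_j\|_{C^{\bar r}(\BB_j)}\le C\omega_j+C\theta^{\alpha(n-j)}\tau_j ,
$$
where the left-hand side is the supremum of the derivatives of order at most $\bar r$.

Now, $D^{\bar r}\phi_{j+1}$ equals $a\cdot(D^{\bar r}\phi_j\circ h)(Dh,\dots,Dh)$ plus terms which are linear in the lower derivatives of $\phi_j$, with uniformly $\alpha$-H\"older coefficients. Hence
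$$
\tau_{j+1}\le\Lambda\theta^r\tau_j+C\|\phi_j\|_{C^{\bar r}(\BB_j)}
\le\Lambda\theta^r\big(1+C\theta^{\alpha(n-j)}\big)\tau_j+C\omega_j .
$$
The product of the factors in parentheses is bounded independently of $n$. Therefore
\begin{equation}\label{eq.LY1}
\|\phi_n\|\le C(\tau_n+\omega_n)\le C(\Lambda\theta^r)^n\|\phi\|+C_n\,\omega_0 .
\end{equation}

Let $\vep\in(0,1)$. By (S3), applied to a small cylinder around $x$, the set $\iota_k(W)$ contains a ball of radius $c=c(\vep)\le\vep$ inside the $\vep$-neighborhood of $z_0$. On that ball, the Taylor polynomial of $\phi$ of degree $\bar r$ at the center is bounded by $|\phi|_W+Cc^r\|\phi\|$. So the derivative of order $i\le\bar r$ at the center is bounded by $Cc^{-i}(|\phi|_W+c^r\|\phi\|)$. It follows that
$$
\omega_0\le C\vep^\alpha\|\phi\|+C_\vep|\phi|_W .
$$
Take $n$ such that $C(\Lambda^2\theta^r)^n\le1/4$ and then take $\vep$ small. Multiplying \eqref{eq.LY1} by $\Lambda^n$, we get the first claim for $\sigma^n$. The same argument gives \eqref{eq.LY1} for $\hat\cL$, with $\Lambda^2$ in the place of $\Lambda$, and that yields the second claim.
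\end{proof}

From now on we assume that the conclusion of Lemma~\ref{l.LY} holds for both structures. If $\phi$ does not vanish on $\iota_k(W)$, define its \emph{complexity} and its \emph{oscillation} by
$$
K(\phi)=\frac{\|\phi\|}{\min_{\iota_k(W)}|\phi|}
\quand
R(\phi)=\frac{|\phi|_W}{\min_{\iota_k(W)}|\phi|}\le K(\phi).
$$
Since $\|a^{-1}\|\le\Lambda$, Lemma~\ref{l.LY} gives
\begin{equation}\label{eq.K}
K(\cL\phi)\le\tfrac12K(\phi)+C_0R(\phi).
\end{equation}

Let $\PP$ be the projective space of $\CC^2$, with the distance $d(u,w)=|\det(u,w)|$ for unit representatives $u,w$. The \emph{line field} of $\phi$ is the map $\ell:W\to\PP$ spanned by $v_\phi$. There is $\gamma>0$ such that
\begin{equation}\label{eq.holder}
d(\ell(x),\ell(y))\le CK(\phi)\,d(x,y)^\gamma
\quand
\frac{|v_\phi(x)|}{|v_\phi(y)|}\le1+CK(\phi)\,d(x,y)^\gamma
\end{equation}
for $x,y\in W$. Moreover, the unit ball of $C^r$ is compact for uniform convergence, and $\iota_k(x)$ and $Q_k(x)$ are continuous in $(k,x)$. So, for each $K$,
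\begin{equation}\label{eq.compact}
\begin{gathered}
\text{the set of triples $(k,W,\ell)$, where $k\le\infty$ and $\ell$ is the line field}\\
\text{of a section over $W$ with complexity at most $K$, is compact.}
\end{gathered}
\end{equation}

\begin{proposition}\label{p.tight}
Given $K_0$ and $\delta>0$ there is $K_1$ with the following property. If $\phi$ is a section over $W$ with $K(\phi)\le K_0$ then, for every $n$, the descendants of generation $n$ with complexity larger than $K_1$ have total weight $\sum p_k(W,W')$ at most $\delta$.
\end{proposition}

\begin{proof}
Let $\phi=\phi_0,\phi_1,\dots$ be a random line of descent, in which each child is chosen with probability $p_k$. Call a section \emph{flat} if $R\le K/(4C_0)$. By \eqref{eq.K}, we have $K(\phi_{j+1})\le\frac34K(\phi_j)$ if $\phi_j$ is flat, and $K(\phi_{j+1})\le2C_0K(\phi_j)$ in any case.

If $\phi_j$ is not flat then $|\phi_j\circ\iota_k|>\|\phi_j\|/(4C_0)$ at some point of its leaf. Hence $|\phi_j\circ\iota_k|\ge\|\phi_j\|/(8C_0)$ on some cylinder of generation $l$, where $l$ is a constant. The corresponding descendant has complexity at most a constant $C_1$, which we take larger than $K_0$. Thus, conditioned on the first $j$ steps, $K(\phi_{j+l})\le C_1$ with probability at least $p_0^l$.

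Suppose that $K(\phi_n)>K_1>C_1$. Let $j<n$ be the last time before $n$ with $K(\phi_j)\le C_1$, and let $b$ be the number of non-flat times in $[j,n)$. Then $K_1<C_1(2C_0)^b(3/4)^{n-j-b}$, and so
$$
b\ge b_j:=c\,(n-j)+c\log(K_1/C_1)
$$
for a constant $c>0$. For fixed $j$, define stopping times as follows: $s_1$ is the first non-flat time $\ge j$, and $s_{i+1}$ is the first non-flat time $\ge s_i+l$. In the situation above, at least $b_j/l$ of them are smaller than $n$, and $K(\phi_{s_i+l})>C_1$ for all of these except possibly the last one. This has probability at most $(1-p_0^l)^{b_j/l-1}$. The sum of these bounds over $j<n$ tends to zero as $K_1\to\infty$, uniformly in $n$.
\end{proof}

\section{Random line fields}\label{s.random}

Suppose that Theorem~\ref{t.key} fails, and let $\lambda=\lambda_+(A,\mu)$. The exponent $\lambda_+(A_k,\mu_k)=\inf_n\frac1n\int\log\|A_k^n\|\,d\mu_k$ is non-negative and upper semi-continuous in $k$. So $\lambda>0$ and, restricting to a subsequence,
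\begin{equation}\label{eq.contradiction}
\lambda_+(A_k,\mu_k)\to(1-2\kappa)\lambda\quad\text{for some }\kappa\in(0,1/2].
\end{equation}
This is assumed until the end of Section~\ref{s.maximum}. Let $e^u(x),e^s(x)\in\PP$ be the Oseledets lines of $(A,\mu)$, with exponents $\lambda$ and $-\lambda$.

For finite $k$, let $t_k\in(0,1)$ be a number to be chosen shortly. Pick independently a point $x$ with law $\mu_k$, a uniformly distributed unit vector $\xi\in\CC^2$, and an integer $J$ which takes the value $j\ge0$ with probability $(1-t_k)t_k^j$. Consider the random line field
\begin{equation}\label{eq.U}
U(y)=\big[A_k^J(\sigma^{-J}y)\,Q_k(\sigma^{-J}y)\,\xi\big],\qquad y\in W=W^u(x),
\end{equation}
where $Q_k$ belongs to the unstable structure. Let $\nu_k$ be the law of $(W,U)$ in the Polish space $\cU$ of continuous line fields over unstable leaves. The law of $(x,U)$ is $\hat\nu_k=\rho_k\cdot(\nu_k\times\mu_k^+)$. For every $y\in\Sigma$, let $\eta_{k,y}$ be the law of the line in \eqref{eq.U}. For every stable leaf $V$, define
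$$
m_{k,V}=\int_V\delta_y\times\eta_{k,y}\;d\mu_{k,V}(y).
$$
Equivalently, for any continuous function $g$ on $\Sigma\times\PP$,
\begin{equation}\label{eq.mV}
\int g\,dm_{k,V}=\int g(y,U(y))\,\rho_k(y)\,d\nu_k(W,U),\qquad\{y\}=W\cap V,
\end{equation}
where the integrand is zero if $W\cap V$ is empty. The average $m_k=\int m_{k,V}\,d\mu_k^+(V)$ is the law of $(x,U(x))$.

Write $\|g|u\|$ for the norm of a matrix $g$ restricted to a line $u$. Then
$$
\int\log\|A_k(x)|u\|\,dm_k(x,u)=(1-t_k)\sum_{j\ge0}t_k^j\,(b_{j+1}-b_j),
$$
where $b_j$ is the expected value of $\log|A_k^j(x)Q_k(x)\xi|$. Since $b_j=\int\log\|A_k^j\|\,d\mu_k+O(1)$, the Ces\`aro means of $b_{j+1}-b_j$ converge to $\lambda_+(A_k,\mu_k)$, and so do the Abel means. Hence we may choose $t_k\to1$ in such a way that
\begin{equation}\label{eq.exponent}
\int\log\|A_k(x)|u\|\,dm_k(x,u)\to(1-2\kappa)\lambda .
\end{equation}

Now, $U$ is the line field of a random descendant of the constant section $\xi$. By Proposition~\ref{p.tight} and \eqref{eq.compact}, the sequence $(\nu_k)_k$ is tight. Restricting to a subsequence, it converges weakly to some $\nu$, and $\nu$-almost every $U$ is the line field of a section with finite complexity (for $k=\infty$). Define $\hat\nu$, $m_V$ and $m$ from $\nu$ as before, using \eqref{eq.mV}. By (M1) and tightness, $\hat\nu_k\to\hat\nu$ and $m_k\to m$, the map $V\mapsto m_V$ is continuous, and
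\begin{equation}\label{eq.everyleaf}
m_{k,V_k}\to m_V\quad\text{whenever }V_k\to V .
\end{equation}

\begin{proposition}\label{p.limit}
We have
\begin{equation}\label{eq.m}
m=\int\delta_x\times\big(\kappa\,\delta_{e^s(x)}+(1-\kappa)\,\delta_{e^u(x)}\big)\,d\mu(x).
\end{equation}
On almost every unstable leaf, and on almost every stable leaf, each of $e^s$ and $e^u$ coincides almost everywhere with the line field of a section with finite complexity.
\end{proposition}

\begin{proof}
Let $\cT_k(x,U)=(\sigma x,U')$, where $U'(\sigma y)=A_k(y)U(y)$ on $W^u(\sigma x)$. Applying $\cT_k$ amounts to replacing $J$ with $J+1$, and so it changes $\hat\nu_k$ by at most $2(1-t_k)$ in total variation. The maps $\cT_k$ are continuous and converge uniformly to $\cT$. Hence $\hat\nu$ is $\cT$-invariant, and $m$ is invariant under the projective cocycle. Any invariant measure that projects to $\mu$ is carried by the two Oseledets lines, with constant weights (see \cite[Chapters~5 and~6]{LLE}). By \eqref{eq.exponent}, the weight of $e^s$ is $\kappa$. This proves \eqref{eq.m}.

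Let $\chi$ be the indicator function of $\{U(x)=e^s(x)\}$ and $\bar\chi(W,U)=\mu_W(\{U=e^s\})$. By (M2), $\bar\chi\circ\cT^n$ is the proportion of the set $\{U=e^s\}$ in the cylinder of generation $n$ around $x$. By the martingale theorem, it converges to $\chi$ almost everywhere. Since $\bar\chi\circ\cT^n$ has the same law as $\bar\chi$, it follows that $\bar\chi\in\{0,1\}$ almost everywhere. In other words, almost surely, either $U=e^s$ almost everywhere on $W$, or $U=e^u$ almost everywhere on $W$. By \eqref{eq.m}, the conditional probabilities of these alternatives, given $W$, are $\kappa$ and $1-\kappa$. Both are positive, which proves the claim for unstable leaves.

The inverse cocycles have the same exponents, and so they also satisfy \eqref{eq.contradiction}. Applying the same construction to them, we get the claim for stable leaves.
\end{proof}

\section{Invariant subspaces}\label{s.invariant}

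\begin{proposition}\label{p.holder}
The lines $e^s$ and $e^u$ coincide almost everywhere with H\"older continuous invariant line fields on $\Sigma$ which are transverse at every point.
\end{proposition}

\begin{proof}
For almost every unstable leaf $W$, let $e^s_W$ and $e^u_W$ be the continuous line fields given by Proposition~\ref{p.limit}. They are equivariant, because the measures $\mu_W$ have full support.

We claim that they are transverse at every point of $W$. There is a set of positive measure of points $x$ such that the two line fields over $W^u(x)$ have uniformly bounded H\"older constants and are uniformly transverse at $x$. For almost every $x$, there are infinitely many $n\ge1$ such that $\sigma^{-n}x$ is in that set. If the two line fields were equal at some $y\in W^u(x)$, they would be equal at $\sigma^{-n}y$, which is within $2^{-n}$ from $\sigma^{-n}x$. That is impossible for large $n$, and the claim follows.

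Let $\Pi(x)$ be the projection onto $e^u(x)$ along $e^s(x)$, and $\Pi_W$ be its continuous version on $W$. By the claim,
$$
\Pi_W(x)=Q(x)\,\Phi(\iota(x))\,Q(x)^{-1}\quad\text{for all }x\in W,
$$
for some matrix function $\Phi$ of class $C^r$ on $\BB$. Indeed, the two sections are independent on a neighborhood of $\iota(W)$, and we may multiply the projection they define by a cut-off function. Let $b(W)<\infty$ be the least $C^r$ norm of such a $\Phi$. It is lower semi-continuous in $(W,\Pi_W)$, and so it is measurable in $W$. The same considerations apply to stable leaves. In particular, $\Pi$ is essentially bounded on almost every stable leaf.

Fix $n$ so large that, for any $\Phi$, the function $\Phi\circ\iota$ varies by at most $\|\Phi\|/(4C_0)$ on each cylinder of generation $n$. If $H$ is large then the stable leaves on which $\|\Pi\|\le H$ almost everywhere meet every such cylinder in a set of positive measure. By (M1) and Fubini, for almost every $W$, every cylinder of generation $n$ in $W$ contains a point where $\|\Pi_W\|\le H$. So the optimal $\Phi$ satisfies $|\Phi|_W\le CH+b(W)/(4C_0)$. Since $\hat\cL\Phi$ represents $\Pi_{W'}$ for each child $W'$, Lemma~\ref{l.LY} gives
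$$
b(W^u(\sigma x))\le\tfrac34\,b(W^u(x))+CC_0H\quad\text{for almost every }x .
$$
As $\mu$ is invariant and $b$ is finite, this implies that $b\le4CC_0H$ almost everywhere. Therefore the maps $\Pi_W$ are uniformly H\"older. By symmetry, the same is true on stable leaves.

Thus there is a set $X$ of full measure such that $\|\Pi(x)-\Pi(y)\|\le Cd(x,y)^\gamma$ whenever $x,y\in X$ lie in the same leaf. By (M1), for almost every pair $(x,y)$ with $x_0=y_0$, the point $(x^-,y^+)$ is in $X$. Hence $\|\Pi(x)-\Pi(y)\|\le2Cd(x,y)^\gamma$ for almost every such pair, and $\Pi$ has a H\"older version on $\Sigma$. By continuity, this version is an invariant projection of rank one at every point.
\end{proof}

From now on, $e^s$ and $e^u$ denote these continuous line fields.

\begin{corollary}\label{c.everyleaf}
For any convergent sequence of stable leaves $V_k\to V$,
$$
m_{k,V_k}\to\int_V\delta_x\times\big(\kappa\,\delta_{e^s(x)}+(1-\kappa)\,\delta_{e^u(x)}\big)\,d\mu_V(x).
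$$
\end{corollary}

\begin{proof}
By \eqref{eq.m}, the right-hand side equals $m_V$ for almost every $V$. Both are continuous in $V$, and so they are equal for every $V$. Now use \eqref{eq.everyleaf}.
\end{proof}

\section{Test fields and depth}\label{s.tests}

In this section and the next, all sections refer to the \emph{stable} structure. If $\ell$ is a line field over a stable leaf $V$, its descendant over $V'\subset\sigma^{-n}V$ is
$$
\ell'(x)=A_k^n(x)^{-1}\ell(\sigma^nx).
$$
Let $c_*=\frac12\min_\Sigma d(e^s,e^u)>0$. Near $e^s$, one controls all the descendants of a section, and not just most of them:

\begin{lemma}\label{l.recovery}
There is a constant $K_*$ with the following property. Given $K_1$, there is $n_1$ such that for each $n\ge n_1$ there is $\vep>0$ for which the following holds when $k$ is large. If a section $\phi$ over $V$ has $K(\phi)\le K_1$ and its line field is $\vep$-close to $e^s$, then every descendant of generation $n$ has complexity at most $K_*$ and its line field is $c_*$-close to $e^s$.
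\end{lemma}

\begin{proof}
For fixed $n$, the last assertion follows from the invariance of $e^s$ and the uniform convergence $A_k\to A$. Let $\phi_0,\dots,\phi_n$ be a line of descent, over leaves $V_0,\dots,V_n$. For $x\in V_j$ we have $v_{\phi_j}(x)=A_k^j(x)^{-1}v_\phi(\sigma^jx)$. If $\vep$ is small and $k$ is large, depending on $n$, then $|v_{\phi_j}(x)|$ is within a factor $2$ from
$$
|v_\phi(\sigma^jx)|\;\big/\;\|A^j(x)|e^s(x)\| .
$$
The logarithm of the denominator is a Birkhoff sum of a H\"older function, so its variation on the stable leaf $V_j$ is bounded independently of $j$. The numerator is controlled by \eqref{eq.holder}, because $\sigma^jV_j$ has diameter at most $2^{-j}$. Hence $R(\phi_j)\le C_2(1+K_12^{-\gamma j})$, with $C_2$ independent of $K_1$ and $n$. By \eqref{eq.K},
$$
K(\phi_n)\le2^{-n}K_1+C_0C_2\sum_{j<n}2^{-(n-1-j)}\big(1+K_12^{-\gamma j}\big).
$$
This is less than $K_*=2C_0C_2+1$ when $n$ is large, depending only on $K_1$.
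\end{proof}

By Proposition~\ref{p.limit}, we may fix a stable leaf $V^\circ$ and a section $\phi^\circ$ over it whose line field, for $k=\infty$, is $e^s$. Fix $K_0>\max\{K_*,K(\phi^\circ)\}$. A line field over a stable leaf is a \emph{test field} (for the index $k$) if it is $c_*$-close to $e^s$ at every point and it is the line field of a section with complexity at most $K_0$. Test fields stay at distance at least $c_*$ from $e^u$.

Define the \emph{depth} of a pair of lines by $\Delta(u,w)=-\log d(u,w)\in[0,\infty]$. For $g\in G$,
\begin{equation}\label{eq.depth}
\Delta(gu,gw)=\Delta(u,w)+\log\|g|u\|+\log\|g|w\| .
\end{equation}
Let $L=2\sup_{k,x}\log\|A_k(x)\|$, and note that $L\ge2\lambda$. By \eqref{eq.depth}, conditioned on $J=j$, the line in \eqref{eq.U} satisfies
\begin{equation}\label{eq.young}
\int\Delta(U(y),w)\,d\xi\le jL+C\quad\text{for all }y\in\Sigma\text{ and }w\in\PP .
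\end{equation}
Take $\beta=\kappa\lambda/L$, so that $0<\beta\le\kappa/2$. Given a continuous line field $\ell$ over a stable leaf $V$ and a number $T\ge0$, define
$$
\Psi_k(V,\ell,T)=\int\min\big\{\Delta(u,\ell(x)),\,T\big\}\,dm_{k,V}(x,u)-\beta T .
$$
Let $S_k$ be the supremum of $\Psi_k$ over all stable leaves $V$, all test fields $\ell$ over $V$, and all $T\ge0$.

\begin{lemma}\label{l.sup}
$S_k$ is finite for every large $k$, and $S_k\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq.young}, we have $S_k\le L/(1-t_k)+C$. Now regard $\phi^\circ$ as a section for the index $k$. Its line field $\ell_k^\circ$ converges uniformly to $e^s$, and it is a test field for large $k$. By Corollary~\ref{c.everyleaf},
$$
\liminf_kS_k\ge\lim_k\Psi_k(V^\circ,\ell^\circ_k,T)\ge(\kappa-\beta)T
$$
for every $T$.
\end{proof}

\begin{lemma}\label{l.transfer}
For any $(V,\ell,T)$ and $n\ge1$,
$$
\begin{aligned}
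\Psi_k(V,\ell,T)\le{}&\sum_{V'}p_k(V,V')\,\Psi_k(V',\ell',T+nL)\\
&+\beta nL+I_{k,n}(V,\ell)+(1-t_k^n)(nL+C),
\end{aligned}
$$
where the sum is over the descendants of generation $n$, and
$$
I_{k,n}(V,\ell)=\sum_{V'}p_k(V,V')\int\big(\log\|A_k^n(x)|u\|+\log\|A_k^n(x)|\ell'(x)\|\big)\,dm_{k,V'}(x,u).
$$
Moreover, $|I_{k,n}|\le nL$.
\end{lemma}

\begin{proof}
Split $m_{k,V}$ according to whether $J<n$ or $J\ge n$. By \eqref{eq.young}, the first part contributes at most $(1-t_k^n)(nL+C)$ to the integral in $\Psi_k$. By \eqref{eq.U} and (M2), the second part is the image of $t_k^n\sum_{V'}p_k(V,V')\,m_{k,V'}$ under $(x,u)\mapsto(\sigma^nx,A_k^n(x)u)$. Let $\Theta$ be the integrand in $I_{k,n}$, so that $|\Theta|\le nL$. By \eqref{eq.depth},
$$
\begin{aligned}
0\le\min\big\{\Delta(A_k^n(x)u,\ell(\sigma^nx)),T\big\}
&=\Theta+\min\big\{\Delta(u,\ell'(x)),T-\Theta\big\}\\
&\le\Theta+\min\big\{\Delta(u,\ell'(x)),T+nL\big\}.
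\end{aligned}
$$
Integrate, and use $t_k^n\le1$.
\end{proof}

\section{The maximum principle}\label{s.maximum}

Choose test fields $\ell_k$ over stable leaves $V_k$, given by sections $\phi_k$ with $K(\phi_k)\le K_0$, and numbers $T_k$ such that
\begin{equation}\label{eq.nearmax}
\Psi_k(V_k,\ell_k,T_k)\ge S_k-1/k .
\end{equation}
The left-hand side is at most $T_k$, so $T_k\to\infty$ by Lemma~\ref{l.sup}. By \eqref{eq.compact}, we may assume that $V_k\to V$ and that $\ell_k$ converges uniformly to a line field $\ell$ over $V$. For large $k$, the descendants of $V_k$ and those of $V$ are labeled by the same words. Corresponding weights converge, and so do corresponding line fields.

\begin{proposition}\label{p.optimal}
$\ell=e^s$ at every point of $V$.
\end{proposition}

\begin{proof}
Let $Z$ be the closed set $\{x\in V:\ell(x)=e^s(x)\}$, and suppose that $Z\neq V$. Then $\omega=\mu_V(V\setminus Z)$ is positive. Put $\delta=\beta\omega/4$. Let $K_1$ be given by Proposition~\ref{p.tight} for $K_0$ and $\delta$. Let $n_1$ and $\vep$ be given by Lemma~\ref{l.recovery} for $K_1$ and $n=n_1$.

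By \eqref{eq.holder} and the lower bound in (M2), there is $\zeta>0$ with the following property. If a line field over a stable leaf $V'$ comes from a section with complexity at most $K_1$, and it equals $e^s$ on a set of $\mu_{V'}$-measure larger than $1-\zeta$, then it is $\vep/2$-close to $e^s$ on all of $V'$.

Call a cylinder of $V$ \emph{far} if it is disjoint from $Z$, and \emph{dense} if the proportion of $Z$ in it exceeds $1-\zeta$. As $j\to\infty$, the total measure of the far cylinders of generation $j$ tends to $\omega$, because $Z$ is closed. That of the dense ones tends to $1-\omega$, by the martingale theorem. Fix $j$ such that the far cylinders have total measure larger than $\omega-\delta$, and those which are neither far nor dense have total measure less than $\delta$.

Call a dense cylinder \emph{good} if the corresponding descendant of $\phi_k$ has complexity at most $K_1$. Restricting to a subsequence, we may assume that this does not depend on $k$. By the choice of $K_1$, the cylinders which are neither far nor good have total measure less than $2\delta$.

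Let $n=j+n_1$. For large $k$, we estimate $\Psi'_k=\Psi_k(V'_k,\ell'_k,T_k+nL)$ for each descendant of generation $n$, according to the cylinder of generation $j$ it comes from.

\emph{Good cylinders.} By \eqref{eq.compact} and the choice of $\zeta$, the descendant of generation $j$ of $\ell$ is $\vep/2$-close to $e^s$. So that of $\ell_k$ is $\vep$-close to $e^s$. By Lemma~\ref{l.recovery}, $\ell'_k$ is a test field, and so $\Psi'_k\le S_k$.

\emph{Far cylinders.} On such a cylinder $\ell$ is never equal to $e^s$. Nor is it ever equal to $e^u$, because it is a limit of test fields. By invariance and compactness, $\ell'=\lim_k\ell_k'$ is at positive distance from both $e^s$ and $e^u$. By Corollary~\ref{c.everyleaf}, $\Delta(u,\ell'_k(x))$ is bounded independently of $k$ outside a set whose $m_{k,V'_k}$-measure tends to zero. Hence $\Psi'_k\le-\beta T_k+o(T_k)$.

\emph{Remaining cylinders.} We just use $\Psi'_k\le T_k+nL$.

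Since $n$ is fixed and $S_k\ge0$, Lemma~\ref{l.transfer} and \eqref{eq.nearmax} give
$$
S_k-1/k\le S_k-\beta(\omega-\delta)T_k+2\delta T_k+o(T_k)\le S_k-\delta T_k+o(T_k).
$$
This is impossible, because $S_k$ is finite and $T_k\to\infty$.
\end{proof}

We can now reach a contradiction with \eqref{eq.contradiction}. Fix any large $n$. By Proposition~\ref{p.optimal} and Lemma~\ref{l.recovery}, with $K_1=K_0$, \emph{all} the descendants of generation $n$ of $\ell_k$ are test fields when $k$ is large. So Lemma~\ref{l.transfer} and \eqref{eq.nearmax} give
$$
S_k-1/k\le S_k+\beta nL+I_{k,n}(V_k,\ell_k)+(1-t_k^n)(nL+C).
$$
Cancel $S_k$ and let $k\to\infty$. Using Corollary~\ref{c.everyleaf}, (M2) and $\ell=e^s$, we get
\begin{equation}\label{eq.final}
0\le\beta L+\frac1n\int_V\Big[(1+\kappa)\log\|A^n(\sigma^{-n}y)|e^s\|+(1-\kappa)\log\|A^n(\sigma^{-n}y)|e^u\|\Big]d\mu_V(y).
\end{equation}
The two logarithms are backward Birkhoff sums of continuous functions whose integrals are $-\lambda$ and $\lambda$. The set where the time averages converge to these values has full $\mu$-measure and is a union of unstable leaves. By (M1), it has full $\mu_V$-measure, whatever the stable leaf $V$ may be. Letting $n\to\infty$ in \eqref{eq.final}, we find that
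$$
0\le\beta L-(1+\kappa)\lambda+(1-\kappa)\lambda=-\kappa\lambda<0 .
$$
This contradiction proves Theorem~\ref{t.key}, and with it Theorems~\ref{t.A}, \ref{t.B} and~\ref{t.D}.

\section{Proof of Theorem~\ref{t.C}}\label{s.examples}

This section is independent of the previous ones, and some letters are reused. As in \cite{BoV,But}, the perturbation sends the expanding line to the contracting one during a rare event. To keep it small in $C^r$, we use that the contracting line agrees with a $C^r$ function on a large set.

Since the condition $\tau>\theta^{-r}$ is open in $r$, it suffices to construct $B_n$ of class $C^r$. Indeed, after doing so for a slightly larger $r$, we may approximate $B_n$ by $C^\infty$ cocycles and use the upper semi-continuity of $\lambda_+$.

Let $\mu$ be Lebesgue measure. Near the origin we use coordinates in which $f(x^u,x^s)=(\theta^{-1}x^u,\theta x^s)$; for the doubling map, omit $x^s$. Let $O=\{|x^u|<\delta,\ |x^s|<\delta\}$. Define $a_0$ by $e^{2a_0}=\tau$, and fix $b\in(0,a_0)$ with $e^{-2b}\theta^{-r}<1$. If $\delta$ is small, there is a $C^\infty$ function $a:M\to[-a_0,a_0]$ such that $a=-a_0$ on $O$ and $\lambda=\int a\,d\mu>b$. Let
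$$
A=\begin{pmatrix}e^a&0\\0&e^{-a}\end{pmatrix}
\quand
A_\vep=A\begin{pmatrix}1&-\vep\\0&1\end{pmatrix}.
$$
Then $\lambda_+(A)=\lambda$. Writing $S_l=\sum_{i<l}a\circ f^i$, we have
\begin{equation}\label{eq.triangular}
A_\vep^l=\begin{pmatrix}e^{S_l}&-e^{S_l}z_l\\0&e^{-S_l}\end{pmatrix},
\qquad z_l=\vep\sum_{0\le i<l}e^{-2S_i}.
\end{equation}
The limit $z=\lim_l z_l\ge\vep$ is finite almost everywhere.

\subsection*{The perturbation}
Let $O_n=\{\theta^{n+1}\delta<x^u<\theta^n\delta,\ |x^s|<\delta\}$. Take a $C^\infty$ function $g$ with compact support in $O_0$ which equals $1$ on a non-empty open set $O'$. Let
$$
P_H=\{x:S_l(x)\ge lb-H\text{ for all }l\ge0\}.
$$
By the ergodic theorem, $\mu(O'\cap P_{H_0})>0$ for some $H_0>0$. Birkhoff sums have bounded variation along local stable manifolds. So there is $H$ such that $(x^u,\theta^nx^s)\in P_H$ for all $n\ge0$ and $(x^u,x^s)\in O'\cap P_{H_0}$. Let $\Gamma_n\subset O_n$ be the image of $O'\cap P_{H_0}$ under $(x^u,x^s)\mapsto(\theta^nx^u,x^s)$. Then
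\begin{equation}\label{eq.Gamma}
f^n(\Gamma_n)\subset P_H\quand\mu(\Gamma_n)=c\,\theta^n\quad\text{with }c>0 .
\end{equation}

Take a $C^\infty$ function $\chi:\RR\to[0,1]$ equal to $1$ on $[-H,\infty)$ and to $0$ on $(-\infty,-H-1]$, and let
$$
w=\sum_{l\ge0}\chi(S_l-lb)\,e^{-2S_l}.
$$
The $l$th term equals $e^{-2lb}\chi_1(S_l-lb)$, where $\chi_1(t)=\chi(t)e^{-2t}$ and all its derivatives are bounded. The derivatives of $S_l$ of order $i\ge1$ are $O(\theta^{-il})$, so this term has $C^r$ norm $O(e^{-2lb}\theta^{-rl})$. Hence $w$ is of class $C^r$. Moreover, $w\ge1$ everywhere and $z=\vep w$ on $P_H$.

Take $\vep=1/n$. Define $s_n=0$ outside $O_n$ and
$$
s_n(x)=\frac{g(\theta^{-n}x^u,x^s)}{\vep\,e^{2a_0n}\big(\sum_{i=1}^ne^{-2a_0i}+w(f^nx)\big)}\quad\text{on }O_n,
\qquad
B_n=A_\vep\begin{pmatrix}1&0\\s_n&1\end{pmatrix}.
$$
As a function of $(\theta^{-n}x^u,x^s)$, the product $\vep e^{2a_0n}s_n$ is bounded in $C^r$. So $\|s_n\|_{C^r}\le Cn\,e^{-2a_0n}\theta^{-rn}$, and $B_n\to A$ in $C^r$. On $O_n$ we have $S_i=-ia_0$ for $i\le n$. Together with \eqref{eq.Gamma}, this gives
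\begin{equation}\label{eq.kill}
s_n=1/z\quad\text{on }\Gamma_n .
\end{equation}

\subsection*{The exponent}
We claim that $\mu(O_n\cap f^{-j}O_n)\le C\theta^{2n}$ for every $j\ge1$. For $j\le n$ the intersection is empty. For $j>n$, the unstable segments that form $O_n$ are mapped by $f^j$ to unstable segments of length at least $(1-\theta)\delta$. Such a segment has at most a fraction $C\theta^n$ of its length in $O_n$, because each crossing of $O_n$ is part of a crossing of $O$. This proves the claim.

Let $N=\lfloor c_1\theta^{-n}\rfloor$. Let $X_n$ be the set of points $x$ that visit $O_n$ exactly once in the time interval $[0,3N)$, at a time $j\in[N,2N)$ such that $f^jx\in\Gamma_n$. If $c_1>0$ is small then, for large $n$,
$$
\mu(X_n)\ge N\big(c\,\theta^n-3NC\theta^{2n}\big)\ge c_2>0 .
$$
Fix a small $\zeta>0$. Let $Y_n$ be the set where $|S_l-l\lambda|\le\zeta(l+N)$ for all $l\ge0$. By the ergodic theorem, $\mu(Y_n)\to1$.

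Let $x\in X_n\cap Y_n$, and write $y=f^jx$ and $l=3N-j$. By \eqref{eq.kill},
$$
B_n^{3N}(x)=\Big[A_\vep^l(y)\begin{pmatrix}1&0\\1/z(y)&1\end{pmatrix}\Big]\,A_\vep^j(x).
$$
By \eqref{eq.triangular}, the first column of the matrix in brackets is $z^{-1}\big(e^{S_l}(z-z_l),\,e^{-S_l}\big)$, evaluated at $y$. Up to factors $e^{O(\zeta N)}$, its norm is at most $e^{-\lambda l}$, the norm of the second column is at most $e^{\lambda l}$, and the two rows of $A_\vep^j(x)$ have norms at most $e^{\lambda j}$ and $e^{-\lambda j}$. Since $|l-j|\le N$, it follows that
\begin{equation}\label{eq.loss}
\log\|B_n^{3N}\|\le\lambda N+O(\zeta N)\le2\lambda N\quad\text{on }X_n\cap Y_n .
\end{equation}

To deal with the other points, fix $p$ such that $\frac1p\int\log\|A^p\|\,d\mu<\lambda+\zeta$. Since $B_n\to A$ uniformly, $\frac1{3N}\log\|B_n^{3N}\|$ is bounded above by $o(1)$ plus a time average of $\frac1p\log\|A^p\|$ under $f^p$. These averages converge in $L^1$ to a constant less than $\lambda+\zeta$. Combining this with \eqref{eq.loss},
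$$
\lambda_+(B_n)\le\frac1{3N}\int\log\|B_n^{3N}\|\,d\mu\le\lambda+\zeta-\frac{c_2\lambda}3+o(1).
$$
As $\zeta$ is arbitrary, $\limsup_n\lambda_+(B_n)\le(1-c_2/3)\lambda<\lambda_+(A)$. This proves Theorem~\ref{t.C}.

\end{document}
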